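\documentclass[12pt, twoside]{amsart}
\title{Diophantine equations and the Riemann--Roch problem for nef divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We study Zariski's Riemann--Roch problem for nef divisors on smooth complex projective varieties. We prove that the counting function of an arbitrary Diophantine equation occurs as $h^{0}(X,mL)-\chi(X,mL)$ for a nef and big divisor $L$. It follows that $h^{1}(X,mL)$ can grow with any positive rational exponent, and that rationality of the Hilbert series of $L$ is undecidable. We also show that the periodicity theorems of Cutkosky and Srinivas for surfaces fail for a nef and big divisor on a rational threefold.
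\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Riemann--Roch problem asks for the dimension of $H^{0}(X,mL)$ as a function of $m$, where $L$ is a divisor on a projective variety $X$. When the section ring of $L$ is finitely generated, the answer has the following shape:

\begin{defi}
A function $\varphi$ on the positive integers is a \emph{quasi-polynomial} if there are polynomials $Q_{0},\dots,Q_{e-1}$ such that $\varphi(m)=Q_{j}(m)$ for all sufficiently large $m\equiv j \pmod e$.
\end{defi}

For an effective divisor on a surface the section ring need not be finitely generated. Nevertheless \cite{Z} shows that $h^{0}(X,mL)$ differs from a polynomial by a bounded function, and \cite{CS1} answers a question of Zariski by proving that in characteristic zero it is a quasi-polynomial. By \cite{CS2} the fixed part of $|mL|$ is likewise linear in $m$ up to an eventually periodic term.

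The study of surfaces begins by using the Zariski decomposition to pass to a nef divisor. This step is not available in higher dimensions (\cite{C}), and \cite{CS1} gives a divisor on a threefold for which $h^{0}(X,mL)/m^{3}$ has an irrational limit. No such example can be nef: if $L$ is nef and $n=\dim X$, then $h^{i}(X,mL)=O(m^{n-i})$ by a theorem of Fujita (\cite[Theorem 1.4.40]{L}). What remains of Zariski's problem in higher dimensions is therefore the following:

\begin{ques}\label{question}
Let $L$ be a nef divisor on a smooth complex projective variety $X$.
\begin{enumerate}
\item Is $h^{0}(X,mL)$ a quasi-polynomial?
\item Does $h^{i}(X,mL)$ at least have an integral order of growth? That is, if it does not vanish for all large $m$, is $\limsup_{m} m^{-k}h^{i}(X,mL)$ finite and positive for some integer $k$?
\end{enumerate}
\end{ques}

Both parts have a positive answer when $L$ is semiample, and by \cite{CS1} when $L$ is numerically trivial. We know of no earlier answer to either part in general. We show that both answers are negative, and that the discrepancy between $h^{0}$ and $\chi$ can be as complicated as any Diophantine equation. For $P\in\mathbb{Z}[x_{1},\dots,x_{r}]$ set
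$$N_{P}(m)=\#\{k\in\mathbb{Z}_{\geq 0}^{r}\mid k_{1}+\dots+k_{r}=m,\ P(k)=0\}.$$

\begin{thm}[=Theorem \ref{main result}]\label{main thm}
For every $P\in\mathbb{Z}[x_{1},\dots,x_{r}]$ there exist a smooth projective variety $X$ of dimension $r+3$ and a nef and big divisor $L$ on $X$ such that for every $m\geq 1$
$$h^{1}(X,mL)=N_{P}(m-1)\quad\text{and}\quad h^{i}(X,mL)=0\ \text{ for } i\geq 2.$$
In particular $h^{0}(X,mL)=\chi(X,mL)+N_{P}(m-1)$.
\end{thm}

For example, there is a nef and big divisor on a sixfold with $h^{1}(X,mL)=\lceil\sqrt{m}\,\rceil$. Every positive rational exponent occurs, as does logarithmic growth (Corollary \ref{growth}). Furthermore, no algorithm can decide for which $(X,L)$ Question \ref{question} (1) has a positive answer, even in a fixed dimension (Corollary \ref{undecidable}).

The closest earlier work is \cite{CHR}, which studies the multigraded Poincar\'e series of a resolution of a normal surface singularity. It is shown there that in characteristic zero this series is rational when $\Pic^{0}$ of the resolution is semi-abelian, and that it can be irrational otherwise. We owe to \cite{CHR} the idea of exploiting the unipotent part of a Picard group, where a cohomology jump locus can meet a lattice in a nonlinear set. Our main contribution is to show that \emph{every} hypersurface arises in this way, with a jump of exactly one, from a line bundle on an integral curve in a smooth surface. The passage from the curve to $X$ adapts the blow-up construction of \cite{Z} and the split projective bundles of \cite{C}.

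Theorem \ref{main thm} does not reach the first dimension in which Question \ref{question} (1) can fail. An explicit curve of genus two, used in the spirit of \cite{CHR}, covers this case:

\begin{thm}[=Theorem \ref{threefold}]\label{threefold thm}
There exist a smooth rational projective threefold $X$, a nef and big divisor $L$, and a prime divisor $T$ on $X$ such that for every $m\geq 1$
$$h^{0}(X,mL)=\chi(X,mL)+m+1+\delta(m)$$
and $T$ has multiplicity $2-\delta(m)$ in the fixed part of $|mL|$. Here $\delta(m)=1$ if $m=j^{3}+j$ for some integer $j$, and $\delta(m)=0$ otherwise.
\end{thm}

Section \ref{section2} contains background on singular curves, surfaces and projective bundles. In Section \ref{section3} we construct a cuspidal curve whose line bundles detect the zeros of a given polynomial. In Section \ref{section4} we first prove Theorem \ref{threefold thm}, and then prove Theorem \ref{main thm} together with its consequences.

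\section{Preliminaries}\label{section2}

This section gathers the tools that carry the cohomology of a singular curve over to a smooth variety.

\begin{conv}
All varieties are defined over $\mathbb{C}$. We write $\mathbb{N}=\mathbb{Z}_{\geq 0}$ and $|k|=\sum k_{i}$ for $k\in\mathbb{N}^{r}$. The genus of a curve is its arithmetic genus, and $\mathbb{P}(\mathcal{E})$ parametrizes rank one quotients of $\mathcal{E}$.
\end{conv}

\subsection{Singular curves}

Let $Y$ be an integral projective curve of genus $g$ on a smooth surface. Every line bundle $\mathcal{G}$ on $Y$ is represented by a divisor supported in the smooth locus, and $\chi(\mathcal{G})=\deg\mathcal{G}+1-g$. The dualizing sheaf $\omega_{Y}$ is a line bundle of degree $2g-2$, so Serre duality gives
\begin{equation}\label{duality}
H^{1}(Y,\mathcal{G})=0\quad\text{whenever }\deg\mathcal{G}\geq 2g-2\text{ and }\mathcal{G}\not\cong\omega_{Y}.
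\end{equation}

\begin{defi}\label{unipotent}
Suppose that the singular points $q_{1},\dots,q_{n}$ of $Y$ are ordinary cusps. Let $\nu:\widetilde{Y}\to Y$ be the normalization and let $\tau_{a}$ be a uniformizer of $\widetilde{Y}$ at the point over $q_{a}$, so that $\widehat{\mathcal{O}}_{Y,q_{a}}=\mathbb{C}+\tau_{a}^{2}\mathbb{C}[[\tau_{a}]]$. For $\kappa\in\mathbb{C}^{n}$ we define $\mathcal{U}_{\kappa}$ to be the invertible sheaf of rational functions which is generated by $1+\kappa_{a}\tau_{a}$ at $q_{a}$ and by $1$ at every smooth point.
\end{defi}

\begin{lem}\label{kernel}
The map $\kappa\mapsto\mathcal{U}_{\kappa}$ is a group isomorphism from $\mathbb{C}^{n}$ onto the kernel of $\nu^{*}:\Pic(Y)\to\Pic(\widetilde{Y})$.
\end{lem}

\begin{proof}
The sheaf $\nu_{*}\mathcal{O}_{\widetilde{Y}}^{*}/\mathcal{O}_{Y}^{*}$ is supported at the cusps, and $c\mapsto 1+c\tau_{a}$ identifies $\mathbb{C}$ with its stalk at $q_{a}$. The only global units on $Y$ or $\widetilde{Y}$ are constants, so the claim follows from the long exact sequence.
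\end{proof}

\subsection{Nef divisors on surfaces}

Next we describe how to extend line bundles from a curve to nef divisors on a surface.

\begin{defi}
Let $Y$ be an integral curve on a smooth projective surface $S$. A divisor $M$ \emph{isolates} $Y$ if $\mathcal{O}_{Y}(M)\cong\mathcal{O}_{Y}$, $M^{2}>0$, and $M.C>0$ for every integral curve $C\neq Y$.
\end{defi}

In this situation $M$ is nef and big, and $Y^{2}<0$ by the Hodge index theorem.

\begin{lem}\label{ample}
Suppose that $M$ isolates $Y$ and let $B$ be a divisor on $S$. For all sufficiently large integers $c$:
\begin{itemize}
\item[(1)] if $B.Y>0$, then $B+cM$ is ample, and
\item[(2)] if $B.Y=0$, then $B+cM-Y$ is ample and $B+cM$ is nef and big.
\end{itemize}
\end{lem}

\begin{proof}
Since $M$ is big, we can write $aM\sim H+Z$ with $a>0$, $Z$ effective and $B+H$ ample. For $c\geq a$ the divisor $B+cM\sim(B+H)+Z+(c-a)M$ is positive on every curve which is not a component of $Z$. For large $c$ it is also positive on the finitely many components of $Z$ other than $Y$, and it has positive square. If $B.Y>0$ it is positive on $Y$ as well, and (1) follows from the Nakai--Moishezon criterion.

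If $B.Y=0$, then (1) applies to $B-Y$. Thus $B+cM$ is the sum of $Y$ and an ample divisor. As it has degree zero on $Y$, it is nef and big.
\end{proof}

\begin{lem}[cf.~\cite{Z}]\label{blowup}
Let $Y$ be an integral curve on a smooth projective surface $S_{0}$, let $\mathcal{G}_{1},\dots,\mathcal{G}_{s}$ be line bundles on $Y$, and let $b$ be an integer. There is a blow-up $\rho:S\to S_{0}$ of distinct smooth points of $Y$ such that, identifying $Y$ with its strict transform,
\begin{itemize}
\item[(1)] $Y^{2}<b$ on $S$,
\item[(2)] each $\mathcal{G}_{i}$ is the restriction of a line bundle on $S$, and
\item[(3)] some divisor on $S$ isolates $Y$.
\end{itemize}
\end{lem}

\begin{proof}
Choose a reduced divisor $\Sigma_{0}$ in the smooth locus of $Y$ such that each $\mathcal{G}_{i}$ is represented by a divisor supported on $\Sigma_{0}$. Let $H$ be a sufficiently ample divisor on $S_{0}$, so that $H'=H-Y$ is ample, $H'.Y>-b$, and $\mathcal{O}_{Y}(H)(-\Sigma_{0})$ is very ample. Adding to $\Sigma_{0}$ a general member of this last linear system, we obtain a reduced divisor $\Sigma\geq\Sigma_{0}$ in the smooth locus with $\mathcal{O}_{Y}(\Sigma)\cong\mathcal{O}_{Y}(H)$.

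Let $\rho$ be the blow-up of $\Sigma$, with exceptional curves $E_{x}$ for $x\in\Sigma$. The strict transform of $Y$ has square $-H'.Y<b$. Since $E_{x}$ restricts to the point $x$ on $Y$, we have (2). Finally, set
$$M=\rho^{*}H-\sum_{x\in\Sigma}E_{x}=Y+\rho^{*}H'.$$
The first expression shows that $\mathcal{O}_{Y}(M)$ is trivial. The second shows that $M$ is positive on each $E_{x}$ and on each non-exceptional curve other than $Y$. Moreover $M^{2}=M.\rho^{*}H'=H.H'>0$.
\end{proof}

\subsection{Projective bundles}

The last tool converts several divisors into one.

\begin{lem}[cf.~\cite{C} and {\cite[Lemma 2.3.2]{L}}]\label{bundle}
Let $D_{1},\dots,D_{s}$ be nef divisors on a smooth projective variety $W$, at least one of which is big. Let $p:X=\mathbb{P}(\bigoplus\mathcal{O}_{W}(D_{j}))\to W$ and let $L$ be a tautological divisor. Then $L$ is nef and big, and for every divisor $B$ on $W$ and every $m\geq 0$
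$$H^{i}(X,mL+p^{*}B)\cong\bigoplus_{k\in\mathbb{N}^{s},\,|k|=m}H^{i}\Bigl(W,B+\sum_{j}k_{j}D_{j}\Bigr).$$
\end{lem}

\begin{proof}
A direct sum of nef line bundles is nef. The number $L^{\dim X}$ is the sum of all monomials of degree $\dim W$ in the $D_{j}$, so it is positive. For $m\geq 0$ the direct image of $\mathcal{O}_{X}(mL)$ is the $m$th symmetric power of $\bigoplus\mathcal{O}_{W}(D_{j})$ and its higher direct images vanish, which gives the formula.
\end{proof}

\section{Cuspidal curves and the zeros of $P$}\label{section3}

Let $\mathcal{F}$ be a line bundle with $\chi(\mathcal{F})=0$ on a cuspidal curve. The set of $\kappa$ for which $\mathcal{F}\otimes\mathcal{U}_{\kappa}$ has a section is defined by a determinant. Our aim in this section is to prescribe that determinant. To do so we specify the direct image of $\mathcal{F}$ on $\mathbb{P}^{1}$ first, and recover the curve as the spectral curve of a polynomial matrix (cf.~\cite{B}).

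\begin{prop}\label{spectral}
Let $(w_{ab})$ be an $n\times n$ matrix with zero diagonal and with no zero row. There exist an integral curve $Y$ of genus $g\geq 2$ on a Hirzebruch surface whose singularities are $n$ ordinary cusps, uniformizers $\tau_{a}$ as in Definition \ref{unipotent}, and a line bundle $\mathcal{F}$ of degree $g-1$ on $Y$, such that for every $\kappa\in\mathbb{C}^{n}$
$$H^{0}(Y,\mathcal{F}\otimes\mathcal{U}_{\kappa})\cong\Bigl\{c\in\mathbb{C}^{n}\Bigm| c_{a}=\kappa_{a}\sum_{b}w_{ab}c_{b}\ \text{ for every }a\Bigr\}.$$
\end{prop}

\begin{proof}
We first construct the curve. Let $V$ be a vector space with basis $u_{1},\dots,u_{n}$ and define $\beta_{a}\in V^{*}$ by
$$\beta_{a}(u_{b})=(a-b)w_{ab}.$$
By hypothesis $\beta_{a}\neq 0$ and $\beta_{a}(u_{a})=0$. For each $a$ we can therefore choose a basis $e_{1},\dots,e_{n}$ of $V$, depending on $a$, such that $\beta_{a}(e_{1})=1$, $e_{2}=u_{a}$, and $e_{2},\dots,e_{n}$ span $\ker\beta_{a}$. Define $\Phi_{a}(s)\in\End(V)[s]$ by
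$$e_{1}\mapsto e_{2},\qquad e_{2}\mapsto s^{3}e_{1},\qquad e_{l}\mapsto le_{l}\quad(3\leq l\leq n).$$

Let $t$ be the affine coordinate on $\mathbb{P}^{1}$ and set $d=4n+1$. Let $\mathcal{A}$ be the affine space of sections $\Phi$ of $\End(V)\otimes\mathcal{O}_{\mathbb{P}^{1}}(d)$, viewed as polynomials in $t$, such that
$$\Phi(t)\equiv\Phi_{a}(t-a)\pmod{(t-a)^{4}}\qquad\text{for }a=1,\dots,n.$$
The sections of $\mathcal{O}_{\mathbb{P}^{1}}(d)$ restrict surjectively to every subscheme of length $4n+2$. Hence $\mathcal{A}$ is non-empty, and the $1$-jet of $\Phi\in\mathcal{A}$ at any given point $t_{0}\in\mathbb{P}^{1}\setminus\{1,\dots,n\}$ can be prescribed freely. For $\Phi\in\mathcal{A}$, let $Y$ be the curve
$$\det(y-\Phi(t))=0$$
in the total space of $\mathcal{O}_{\mathbb{P}^{1}}(d)$, which is an open subset of the Hirzebruch surface $\mathbb{F}_{d}$. The projection $\pi:Y\to\mathbb{P}^{1}$ is finite of degree $n$.

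We claim that for general $\Phi$ the curve $Y$ is smooth away from the fibers over $1,\dots,n$. Fix a point $(t_{0},y_{0})$ outside these fibers and, in local coordinates, put $B=y_{0}-\Phi(t_{0})$ and $B'=\Phi'(t_{0})$. This point is a singular point of $Y$ exactly when
$$\det B=0,\qquad\tr(\adj B)=0,\qquad\tr((\adj B)B')=0.$$
Since the determinant is irreducible and $\tr(\adj B)$ is a non-zero polynomial of smaller degree, the first two equations define a set of codimension $2$. Where $\adj B\neq 0$, the third is a non-trivial linear condition on $B'$. The set where $\adj B=0$ has codimension $4$. Thus being singular at $(t_{0},y_{0})$ is a condition of codimension at least $3$ in $\mathcal{A}$. As $(t_{0},y_{0})$ varies in a surface, the claim follows. From now on we fix a general $\Phi$.

Now consider the fiber over $a$ and put $s=t-a$. Modulo $s^{4}$, the characteristic polynomial of $\Phi$ is $(y^{2}-s^{3})\prod_{l\geq 3}(y-l)$. By Hensel's lemma it has a monic factor in $\mathbb{C}[[s]][y]$ congruent to $y^{2}-s^{3}$ modulo $s^{4}$. So the only singular point of $Y$ in this fiber is an ordinary cusp $q_{a}$ at $y=0$, and $\tau_{a}=y/s$ is a uniformizer on the normalization. From
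$$\pi_{*}\mathcal{O}_{Y}\cong\bigoplus_{i=0}^{n-1}\mathcal{O}_{\mathbb{P}^{1}}(-id)$$
and $n\geq 2$ we see that $Y$ is connected of genus $g\geq d-1\geq 2$. Since $Y$ is reduced and unibranch at every point, it is integral.

We next define $\mathcal{F}$. By the Cayley--Hamilton theorem, letting $y$ act by $\Phi$ makes $V\otimes\mathcal{O}_{\mathbb{P}^{1}}(-1)$ a module over $\pi_{*}\mathcal{O}_{Y}$. Thus
$$V\otimes\mathcal{O}_{\mathbb{P}^{1}}(-1)=\pi_{*}\mathcal{F}$$
for a torsion-free sheaf $\mathcal{F}$ of rank one on $Y$ with $\chi(\mathcal{F})=0$. We identify $\mathcal{O}_{\mathbb{P}^{1}}(-1)$ with the sheaf of functions vanishing at $\infty$.

The completed stalk of $\pi_{*}\mathcal{F}$ at $a$ decomposes as $V[[s]]=W\oplus W'$, where $W$ is the completion of $\mathcal{F}$ at $q_{a}$ and $W'$ comes from the other points of the fiber. Idempotents in a commutative ring lift uniquely modulo nilpotents. Hence the projection onto $W$ agrees modulo $s^{4}$ with the corresponding projection for $\Phi_{a}$, namely the projection onto $\langle e_{1},e_{2}\rangle$ along $\langle e_{3},\dots,e_{n}\rangle$. If $e\in W$ denotes the image of $e_{1}$, then
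\begin{equation}\label{congruence}
e\equiv e_{1}\quad\text{and}\quad ye\equiv u_{a}\pmod{s^{4}V[[s]]}.
\end{equation}
By Nakayama's lemma $e$ and $ye$ form a basis of $W$ over $\mathbb{C}[[s]]$, so $e$ generates $W$ over $\widehat{\mathcal{O}}_{Y,q_{a}}$. Therefore $\mathcal{F}$ is a line bundle, necessarily of degree $g-1$.

It remains to compute the sections of $\mathcal{F}\otimes\mathcal{U}_{\kappa}$. Let $\mathfrak{m}=(s,y)$ be the maximal ideal of $\widehat{\mathcal{O}}_{Y,q_{a}}$. The module $\mathfrak{m}W\oplus W'$ contains $sV[[s]]$ and its image in $V$ is spanned by $e_{2},\dots,e_{n}$. Hence
$$\mathfrak{m}W\oplus W'=\{v\in V[[s]]\mid\beta_{a}(v(0))=0\}.$$
The completion of $\mathcal{U}_{\kappa}$ at $q_{a}$ is $\mathbb{C}(1+\kappa_{a}\tau_{a})+\mathfrak{m}$, and \eqref{congruence} shows that $(1+\kappa_{a}\tau_{a})e\equiv e_{1}+\kappa_{a}u_{a}/s$ modulo $s^{3}V[[s]]$. So the completed stalk of $\pi_{*}(\mathcal{F}\otimes\mathcal{U}_{\kappa})$ at $a$ is
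\begin{equation}\label{lattice}
\Bigl\{\frac{c\,u_{a}}{s}+v\Bigm| c\in\mathbb{C},\ v\in V[[s]],\ c=\kappa_{a}\beta_{a}(v(0))\Bigr\}.
\end{equation}
A global section of $\mathcal{F}\otimes\mathcal{U}_{\kappa}$ is thus a $V$-valued rational function which vanishes at $\infty$, is regular away from $1,\dots,n$, and lies in \eqref{lattice} at each $a$. Such a function has the form $\sum_{b}c_{b}u_{b}/(t-b)$, and the condition at $a$ reads
$$c_{a}=\kappa_{a}\sum_{b\neq a}\frac{\beta_{a}(u_{b})}{a-b}\,c_{b}=\kappa_{a}\sum_{b}w_{ab}c_{b}.$$
\end{proof}

We now write a polynomial as a linear system of this kind, by a simple form of the encoding used in \cite{V}. Given line bundles $\Lambda_{1},\dots,\Lambda_{r}$ and $k\in\mathbb{Z}^{r}$, we write $\Lambda^{k}=\bigotimes\Lambda_{i}^{k_{i}}$.

\begin{thm}\label{curve}
Let $P\in\mathbb{Z}[x_{1},\dots,x_{r}]$. There exist an integral curve $Y$ of genus $g\geq 2$ on a Hirzebruch surface, a line bundle $\Theta$ of degree $g-1$, and line bundles $\Lambda_{1},\dots,\Lambda_{r}$ of degree $0$ on $Y$ such that for every $k\in\mathbb{Z}^{r}$:
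\begin{itemize}
\item[(1)] $h^{1}(Y,\Theta\otimes\Lambda^{k})$ equals $1$ if $P(k)=0$ and equals $0$ otherwise, and
\item[(2)] $H^{1}(Y,\Theta^{j}\otimes\Lambda^{k})=0$ for every $j\geq 2$.
\end{itemize}
\end{thm}

\begin{proof}
Write
$$1-P=\sum_{h=1}^{J}\gamma_{h}\,x_{i(h,1)}\cdots x_{i(h,\ell_{h})},$$
where $J\geq 1$, $\gamma_{h}\in\mathbb{Z}$ and $\ell_{h}\geq 0$. Let $z$ be a constant, to be chosen below. Introduce unknowns $c_{0}$, $c_{*}$, and $c_{h,l}$ for $1\leq h\leq J$ and $0\leq l\leq\ell_{h}$, and consider the system
\begin{equation}\label{system}
\begin{aligned}
c_{h,0}&=\gamma_{h}\,c_{0}, & c_{h,l}&=k_{i(h,l)}\,c_{h,l-1}\quad(1\leq l\leq\ell_{h}),\\
c_{0}&=\sum_{h}c_{h,\ell_{h}},\qquad & c_{*}&=z\,c_{0}.
\end{aligned}
\end{equation}
All the unknowns are determined by $c_{0}$, and the one remaining condition is $c_{0}=(1-P(k))c_{0}$. So the space of solutions has dimension $1$ if $P(k)=0$ and dimension $0$ otherwise.

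After numbering the unknowns, \eqref{system} takes the form $c_{a}=\kappa_{a}\sum_{b}w_{ab}c_{b}$. Here $(w_{ab})$ is a fixed matrix of zeros and ones with zero diagonal and no zero row, and the coordinates of $\kappa$ are the numbers $\gamma_{h}$, $k_{i(h,l)}$, $1$ and $z$. Thus
$$\kappa=\kappa^{0}+z\kappa^{*}+k_{1}\kappa^{1}+\dots+k_{r}\kappa^{r}$$
for fixed vectors $\kappa^{0},\kappa^{*},\kappa^{1},\dots,\kappa^{r}$, where $\kappa^{*}$ has $*$-coordinate $1$ and the others have $*$-coordinate $0$. Take $Y$ and $\mathcal{F}$ as in Proposition \ref{spectral} and set
$$\Theta_{0}=\mathcal{F}\otimes\mathcal{U}_{\kappa^{0}},\qquad\Theta=\Theta_{0}\otimes\mathcal{U}_{z\kappa^{*}},\qquad\Lambda_{i}=\mathcal{U}_{\kappa^{i}}.$$
By Lemma \ref{kernel} we have $\Theta\otimes\Lambda^{k}\cong\mathcal{F}\otimes\mathcal{U}_{\kappa}$. This line bundle has $h^{0}=h^{1}$, so (1) holds for any $z$.

For $j\geq 3$, (2) follows from \eqref{duality} by degree. For $j=2$ we must choose $z$ so that $\Theta^{2}\otimes\Lambda^{k}\not\cong\omega_{Y}$ for all $k$. If $\Theta_{0}^{2}\otimes\omega_{Y}^{-1}$ is non-trivial on the normalization of $Y$, any $z$ will do. Otherwise $\Theta_{0}^{2}\otimes\omega_{Y}^{-1}\cong\mathcal{U}_{\mu}$ for some $\mu$, and we choose $z\in\{0,1\}$ with $\mu_{*}+2z\neq 0$. Then $\Theta^{2}\otimes\Lambda^{k}\otimes\omega_{Y}^{-1}$ corresponds to a vector with $*$-coordinate $\mu_{*}+2z$, and it is non-trivial by Lemma \ref{kernel}.
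\end{proof}

\section{Applications to the Riemann--Roch problem}\label{section4}

We begin with the threefold of Theorem \ref{threefold thm}, where the conormal bundle of the curve plays the role of $\Theta$. After that we establish Lemma \ref{surface}, which transfers Theorem \ref{curve} to a smooth surface, and deduce the remaining results from it.

\subsection{Failure of periodicity in dimension three}

Let $Y$ be the curve in the total space of $\mathcal{O}_{\mathbb{P}^{1}}(3)$ with affine equation $y^{2}=x^{5}$, regarded as a curve on $\mathbb{F}_{3}$. It is a double cover $\pi:Y\to\mathbb{P}^{1}$ of genus $2$, normalized by $(x,y)=(u^{2},u^{5})$, and its only singular point is $u=0$. The smooth locus is an affine line with coordinate $z=1/u$. We write $[z]$ for the point with coordinate $z$ and put $o=[0]$.

The points $[z]$ and $[z']$ lie in the same fiber of $\pi$ exactly when $z'=\pm z$, and $\pi^{*}\mathcal{O}(1)\cong\mathcal{O}_{Y}(2o)$. This line bundle has degree $2$ and two independent sections, so it is $\omega_{Y}$. The normal bundle of $Y$ in $\mathbb{F}_{3}$ is $\pi^{*}\mathcal{O}(6)\cong\mathcal{O}_{Y}(12o)$.

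\begin{lem}\label{genus two}
The rule $\sum n_{z}[z]\mapsto(\sum n_{z}z,\sum n_{z}z^{3})$ defines a homomorphism $\alpha:\Pic(Y)\to\mathbb{C}^{2}$, and a line bundle $\mathcal{G}$ is determined by $\deg\mathcal{G}$ and $\alpha(\mathcal{G})$. If $\deg\mathcal{G}=1$ and $\alpha(\mathcal{G})=(a,b)$, then $h^{0}(\mathcal{G})=h^{1}(\mathcal{G})$ equals $1$ if $b=a^{3}$ and equals $0$ otherwise.
\end{lem}

\begin{proof}
A divisor $\sum n_{z}[z]$ of degree zero is the divisor of $\varphi=\prod(1-zu)^{n_{z}}$ on the normalization. It is principal on $Y$ exactly when $\varphi\in\mathbb{C}[[u^{2},u^{5}]]$, that is, when the coefficients of $u$ and $u^{3}$ in $\log\varphi$ vanish. These coefficients are $-\sum n_{z}z$ and $-\frac{1}{3}\sum n_{z}z^{3}$, which proves the first statement.

An effective Cartier divisor of degree one is a smooth point $[z]$, and distinct smooth points are not linearly equivalent. Since $\alpha([z])=(z,z^{3})$ and $\chi(\mathcal{G})=0$, the second statement follows.
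\end{proof}

\begin{thm}\label{threefold}
There exist a smooth rational projective threefold $X$, a nef and big divisor $L$, and a prime divisor $T$ on $X$ such that for every $m\geq 1$
$$h^{0}(X,mL)=\chi(X,mL)+m+1+\delta(m)$$
and $T$ has multiplicity $2-\delta(m)$ in the fixed part of $|mL|$. Here $\delta(m)=1$ if $m=j^{3}+j$ for some integer $j$, and $\delta(m)=0$ otherwise.
\end{thm}

\begin{proof}
Set $Z_{0}=\{1,14,-15,-3,-7,10\}$ and $Z=\{0\}\cup Z_{0}\cup 4Z_{0}$. The thirteen elements of $Z$ have distinct absolute values, and both their sum and the sum of their cubes vanish. By Lemma \ref{genus two} we have $\sum_{z\in Z}[z]\sim 13o$. Let $S$ be the blow-up of $\mathbb{F}_{3}$ at these thirteen points, with exceptional curves $E_{z}$, and identify $Y$ with its strict transform. Then
$$\mathcal{O}_{Y}(Y)\cong\mathcal{O}_{Y}(-o),\qquad Y^{2}=-1,\qquad K_{S}.Y=3.$$

Let $F$ be a fiber of $S\to\mathbb{P}^{1}$. We claim that $M=2Y+F$ isolates $Y$. Its restriction to $Y$ is trivial, and $M^{2}=M.F=4$. An integral curve $C\neq Y$ with $M.C\leq 0$ would be a component of a fiber and disjoint from $Y$. But each $E_{z}$ meets $Y$. So does the strict transform of each fiber of $\mathbb{F}_{3}$, since $Y.F=2$ and we have blown up at most one point in any fiber. This proves the claim.

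The divisor $R_{z}=E_{z}-E_{0}$ has degree zero on $Y$, and $\alpha(R_{z}|_{Y})=(z,z^{3})$. Define
$$D_{1}=27R_{1}+R_{-3}+cM,\qquad D_{2}=-576(3R_{1}+R_{-3})+cM.$$
Then $\alpha(D_{1}|_{Y})=(24,0)$ and $\alpha(D_{2}|_{Y})=(0,24^{3})$. Since $(-4Y-K_{S}).Y=1$, Lemma \ref{ample} allows us to choose $c$ so that each $D_{i}$ is nef and big and each $D_{i}-4Y-K_{S}$ is ample.

Fix $k\in\mathbb{N}^{2}\setminus\{0\}$ and put $D=k_{1}D_{1}+k_{2}D_{2}$. Let $\epsilon(k)=1$ if $k_{2}=k_{1}^{3}$ and $\epsilon(k)=0$ otherwise. Consider the exact sequences
$$0\to\mathcal{O}_{S}(D-(j+1)Y)\to\mathcal{O}_{S}(D-jY)\to\mathcal{G}_{j}\to 0,$$
where $\mathcal{G}_{j}$ is the line bundle of degree $j$ on $Y$ with $\alpha(\mathcal{G}_{j})=(24k_{1},24^{3}k_{2})\neq(0,0)$. In particular $\mathcal{G}_{0}\not\cong\mathcal{O}_{Y}$ and $\mathcal{G}_{2}\not\cong\omega_{Y}$. By \eqref{duality} and Lemma \ref{genus two} we have:
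$$\begin{array}{c|cccc}
j & 0 & 1 & 2 & 3\\ \hline
h^{0}(\mathcal{G}_{j}) & 0 & \epsilon(k) & 1 & 2\\
h^{1}(\mathcal{G}_{j}) & 1 & \epsilon(k) & 0 & 0
\end{array}$$
The divisor $D-4Y-K_{S}$ is ample, so $D-4Y$ has no higher cohomology by Kodaira vanishing. The sequences for $j=3$ and $j=2$ show that the same is true of $D-3Y$ and $D-2Y$. The sequences for $j=1$ and $j=0$ then give
$$h^{1}(S,D)=1+\epsilon(k),\qquad h^{2}(S,D)=0.$$
Moreover $\mathcal{G}_{0}$ has no sections, while every section of $\mathcal{G}_{1}$ or $\mathcal{G}_{2}$ lifts to $S$. Hence $Y$ has multiplicity $2-\epsilon(k)$ in the fixed part of $|D|$.

Let $p:X=\mathbb{P}(\mathcal{O}_{S}(D_{1})\oplus\mathcal{O}_{S}(D_{2}))\to S$, let $L$ be a tautological divisor, and let $T=p^{*}Y$. There are $m+1$ vectors $k\in\mathbb{N}^{2}$ with $|k|=m$, and exactly $\delta(m)$ of them satisfy $k_{2}=k_{1}^{3}$. Both assertions now follow from Lemma \ref{bundle}, applied with $B$ a multiple of $-Y$.
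\end{proof}

\begin{rem}\label{gaps}
A sequence which eventually satisfies a linear recurrence and has arbitrarily long runs of zeros is eventually zero. So in Theorem \ref{threefold} the Hilbert series $\sum h^{0}(X,mL)t^{m}$ is not rational, and $h^{0}(X,mL)$ is not a quasi-polynomial. Taking the product with $(\mathbb{P}^{s},\mathcal{O}(1))$, we see that Question \ref{question} (1) has a negative answer in every dimension at least three.
\end{rem}

\subsection{Main results}

For a general polynomial we extend $\Theta$ to an ample divisor, and we make the conormal bundle of $Y$ so positive that it contributes no higher cohomology.

\begin{lem}\label{surface}
Let $P\in\mathbb{Z}[x_{1},\dots,x_{r}]$. There exist a smooth rational projective surface $S$, nef and big divisors $D_{1},\dots,D_{r}$, and an ample divisor $A$ on $S$ with the following property. If $k\in\mathbb{N}^{r}$, $j\geq 1$ and $D=jA+\sum k_{i}D_{i}$, then $H^{2}(S,D)=0$ and
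$$h^{1}(S,D)=\begin{cases}1&\text{if }j=1\text{ and }P(k)=0,\\ 0&\text{otherwise.}\end{cases}$$
\end{lem}

\begin{proof}
Take $Y$, $\Theta$ and $\Lambda_{i}$ as in Theorem \ref{curve}. By Lemma \ref{blowup} we may assume that $Y$ lies on a smooth rational surface $S$, that $-Y^{2}>2g-2$, that $\Theta$ and the $\Lambda_{i}$ extend to $S$, and that some divisor $M$ isolates $Y$. Choose divisors $A$ and $D_{i}$ with
$$\mathcal{O}_{Y}(A)\cong\Theta,\qquad\mathcal{O}_{Y}(D_{i})\cong\Lambda_{i}.$$
Then $D_{i}.Y=0$, $A.Y=g-1>0$, and by adjunction
$$(A-2Y-K_{S}).Y=(g-1)-Y^{2}-(2g-2)>0.$$
Adding multiples of $M$ does not change the restrictions to $Y$. So by Lemma \ref{ample} we may assume that the $D_{i}$ are nef and big and that $A$ and $A-2Y-K_{S}$ are ample.

For $D$ as in the statement, $D-2Y-K_{S}$ is the sum of $A-2Y-K_{S}$ and a nef divisor. Hence $D-2Y$ has no higher cohomology by Kodaira vanishing. Since $(D-Y).Y>2g-2$, we have $H^{1}(Y,\mathcal{O}_{Y}(D-Y))=0$, and so $D-Y$ has no higher cohomology either. Therefore
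$$H^{i}(S,D)\cong H^{i}(Y,\Theta^{j}\otimes\Lambda^{k})\qquad\text{for }i>0,$$
and the right-hand side is given by Theorem \ref{curve}.
\end{proof}

\begin{thm}\label{main result}
For every $P\in\mathbb{Z}[x_{1},\dots,x_{r}]$ there exist a smooth projective variety $X$ of dimension $r+3$ and a nef and big divisor $L$ on $X$ such that for every $m\geq 1$
$$h^{1}(X,mL)=N_{P}(m-1)\quad\text{and}\quad h^{i}(X,mL)=0\ \text{ for } i\geq 2.$$
In particular $h^{0}(X,mL)=\chi(X,mL)+N_{P}(m-1)$.
\end{thm}

\begin{proof}
Take $S$, $D_{i}$ and $A$ as in Lemma \ref{surface}. Let $C$ be an elliptic curve, $q\in C$ a point, and $\eta$ a non-torsion divisor of degree zero on $C$. On $S\times C$ consider the nef line bundles $\mathcal{O}_{S}(D_{i})\boxtimes\mathcal{O}_{C}(\eta)$ for $1\leq i\leq r$ and the ample line bundle $\mathcal{O}_{S}(A)\boxtimes\mathcal{O}_{C}(q)$. Let $X$ be the projectivization of their direct sum and let $L$ be a tautological divisor. Then $\dim X=r+3$, and $L$ is nef and big by Lemma \ref{bundle}. The same lemma and the K\"unneth formula give an isomorphism of graded vector spaces
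$$H^{*}(X,mL)\cong\bigoplus_{j+|k|=m}H^{*}\Bigl(S,jA+\sum k_{i}D_{i}\Bigr)\otimes H^{*}(C,jq+|k|\eta),$$
where $j\in\mathbb{N}$ and $k\in\mathbb{N}^{r}$.

If $j=0$, the second factor vanishes because $m\eta$ is a non-trivial divisor class of degree zero. If $j\geq 1$, it has dimension $j$ and is concentrated in degree zero. By Lemma \ref{surface}, the only summands with cohomology in positive degree are those with $j=1$, $|k|=m-1$ and $P(k)=0$. Each of them contributes one dimension to $H^{1}$ and nothing in higher degrees.
\end{proof}

\begin{cor}\label{growth}
For any positive integers $a$ and $b$, there is a nef and big divisor $L$ on a smooth projective variety $X$ of dimension $2a+4$ such that
$$\lim_{m\to\infty}\frac{h^{1}(X,mL)}{m^{a/b}}=\frac{\Gamma(1+1/b)^{a}}{\Gamma(1+a/b)}.$$
In dimension $6$ there is an example with $h^{1}(X,mL)=\lceil\sqrt{m}\,\rceil$ for all $m\geq 1$, and an example for which $h^{1}(X,mL)/\log m$ has a finite positive limit.
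\end{cor}

\begin{proof}
Use the $2a+1$ variables $x_{1},\dots,x_{a},y_{1},\dots,y_{a},w$ and take $P=\sum_{i}(x_{i}+y_{i}-x_{i}^{b})^{2}$. A zero of $P$ in $\mathbb{N}^{2a+1}$ is determined by arbitrary $x\in\mathbb{N}^{a}$ and $w\in\mathbb{N}$, and its coordinates add up to $\sum x_{i}^{b}+w$. Thus
$$N_{P}(m)=\#\{x\in\mathbb{N}^{a}\mid x_{1}^{b}+\dots+x_{a}^{b}\leq m\}.$$
This is asymptotic to $m^{a/b}$ times the volume of $\{x\in\mathbb{R}_{\geq 0}^{a}\mid\sum x_{i}^{b}\leq 1\}$, which is the stated constant. For $a=1$ and $b=2$ we get $N_{P}(m-1)=\lfloor\sqrt{m-1}\rfloor+1=\lceil\sqrt{m}\,\rceil$.

For the last example use the variables $x,y,w$ and take $P=x^{2}-2y^{2}-1$. The solutions of this Pell equation in $\mathbb{N}^{2}$ are given by $x+y\sqrt{2}=(3+2\sqrt{2})^{l}$ with $l\in\mathbb{N}$. Hence $N_{P}(m)=\log m/\log(3+2\sqrt{2})+O(1)$.
\end{proof}

In the next statement, a pair $(X,L)$ is given by equations over $\overline{\mathbb{Q}}$.

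\begin{cor}\label{undecidable}
There is no algorithm which takes a smooth projective variety $X$ and a nef and big divisor $L$ on $X$ and
\begin{itemize}
\item[(1)] for $\dim X=12$, decides whether $H^{1}(X,mL)=0$ for all $m\geq 1$, or
\item[(2)] for $\dim X=14$, decides whether $h^{0}(X,mL)$ is a quasi-polynomial, or
\item[(3)] for $\dim X=14$, decides whether $\sum h^{0}(X,mL)t^{m}$ is a rational function.
\end{itemize}
\end{cor}

\begin{proof}
We first note that a pair $(X,L)$ as in Theorem \ref{main result} can be computed from $P$. The affine space $\mathcal{A}$ of Proposition \ref{spectral} can be defined over $\mathbb{Q}$, so a suitable $\Phi$ is found by running through its rational points and testing smoothness. Two line bundles of the same degree on an integral projective curve are compared by computing $H^{0}$ of their difference. Hence the constant $z$ of Theorem \ref{curve} and the divisors $\Sigma_{0}$ and $\Sigma$ of Lemma \ref{blowup} are found by searches over $\overline{\mathbb{Q}}$ which are known to terminate. In Lemma \ref{surface} it suffices to make $A$, $A-2Y-K_{S}$ and the $D_{i}-Y$ ample, and ampleness is certified by exhibiting a very ample multiple. Finally, $(C,q,\eta)$ can be fixed once and for all over $\overline{\mathbb{Q}}$.

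By a theorem of Matiyasevich (see \cite{J}), there is no algorithm deciding whether a given $P\in\mathbb{Z}[x_{1},\dots,x_{9}]$ has a zero in $\mathbb{N}^{9}$. Together with Theorem \ref{main result} this gives (1).

For (2) and (3), apply Theorem \ref{main result} to the polynomial in eleven variables
$$P'=P(x)^{2}+(x_{1}+\dots+x_{9}+v+w-v^{2})^{2}.$$
If $P$ has no zero in $\mathbb{N}^{9}$, then $h^{0}(X,mL)=\chi(X,mL)$ for all $m\geq 1$. If $P$ has a zero, then $N_{P'}(m)$ is positive for every sufficiently large square $m$ and vanishes whenever $m$ is not a square. As in Remark \ref{gaps}, the Hilbert series is then not rational and $h^{0}(X,mL)$ is not a quasi-polynomial.
\end{proof}

\begin{rem}
The irregular term in Theorem \ref{threefold} is bounded, and the examples of Corollary \ref{growth} have dimension at least six. We have not determined the smallest dimension in which Question \ref{question} (2) fails. In particular, we do not know whether $h^{0}(X,mL)$ always differs from a quasi-polynomial by a bounded function when $L$ is a nef and big divisor on a threefold.
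\end{rem}

\end{document}
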